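\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\kI}{k^{\rm I}}
\newcommand{\kII}{k^{\rm II}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}

\title[Two-solitons for BBM and gKdV]{On the nonexistence of pure two-solitons for the BBM and generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Benjamin--Bona--Mahony (BBM) equation
$$(1-\partial_x^2)\partial_t v+\partial_x(v+v^2)=0,\quad t,x\in\RR,$$
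and a solution converging in $H^1$ to a sum of two solitons as $t\to+\infty$. Numerical experiments going back to the 1970s indicate that it is not a sum of solitons as $t\to-\infty$. This inelasticity was established by Martel, Merle and Mizumachi when one soliton is small, and by Martel and Merle for nearly equal speeds. We prove it for \emph{all} pairs of speeds.

The method also applies to the modified BBM equation and to the gKdV equation $\partial_tu+\partial_x(\partial_x^2u+f(u))=0$ with a general nonlinearity. If $f^{(4)}\le0$, two stable solitons of any size never collide elastically, unless $f$ is of the integrable form $au^2+bu^3$ on the range of the faster one. For small solitons of perturbations of KdV and mKdV, no sign condition is needed.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
This paper is about collisions of solitons for the equations
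\begin{equation}\label{bbm}
(1-\partial_x^2)\partial_t v+\partial_x(v+v^p)=0,\qquad p=2\ \hbox{(BBM)},\quad p=3\ \hbox{(mBBM)},
\end{equation}
and for the generalized Korteweg--de Vries (gKdV) equation. We treat them together in the form
\begin{equation}\label{eq}
\cB\,\partial_tu+\partial_x(\partial_x^2u+f(u))=0,\qquad \cB=1-\beta\partial_x^2,\quad t,x\in\RR,
\end{equation}
where $\beta\ge0$, $f\in C^\infty(\RR)$ and $f(0)=f'(0)=0$. The case $\beta=0$ is (gKdV). The change of unknown $u(t,x)=v(t,x+t)$, which lowers all speeds by $1$, turns \eqref{bbm} into \eqref{eq} with $\beta=1$ and $f(u)=u^p$. Setting $F(u)=\int_0^uf$, the mass and the energy
$$
M(u)=\int u^2+\beta u_x^2,\qquad E(u)=\int u_x^2-2F(u)
$$
are conserved.

A \emph{soliton} is a solution $Q_c(x-ct-\Delta)$, where $c>0$ and $Q_c\in H^1$ is even, positive and satisfies
$$(1+\beta c)Q_c''-cQ_c+f(Q_c)=0.$$
We say that the speed $c$ is \emph{admissible} if $Q_c$ exists and satisfies the usual stability condition $\frac d{dc}M(Q_c)>0$. In this case (see \cite{We}), the operator $L_c=-\partial_x^2+c\cB-f'(Q_c)$ satisfies $L_cQ_c'=0$ and
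\begin{equation}\label{coer}
(g,\cB Q_c)=(g,\cB Q_c')=0\quad\Longrightarrow\quad (L_cg,g)\gtrsim\|g\|_{H^1}^2,
\end{equation}
where $(\cdot,\cdot)$ is the $L^2$ scalar product. For (BBM) and (mBBM), every $c>0$ is admissible.

A solution $u(t)$, continuous in time with values in every $H^s$, is an \emph{outgoing $N$-soliton} with admissible speeds $c_N<\dots<c_1$ if, for some $\gamma>0$, some $\Delta_j\in\RR$ and all $s\ge 0$,
\begin{equation}\label{out}
\forall t\ge0,\quad \Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-\Delta_j)\Big\|_{H^s}\le C_se^{-\gamma t}.
\end{equation}
It is an \emph{ingoing $N$-soliton} if $u(-t,-x)$, which also solves \eqref{eq}, is outgoing. A \emph{pure $2$-soliton} is a solution which is both an outgoing and an ingoing $2$-soliton with the same speeds; the shifts may differ. It describes an elastic collision.

For (BBM) and (mBBM), the rate in \eqref{out} is automatic. Indeed, El Dika and Martel \cite{EM} proved that, for given distinct speeds and given shifts, exactly one $H^1$ solution converges in $H^1$ to the sum of solitons as $t\to+\infty$, and that this convergence is exponential. The $H^s$ estimates follow by integrating \eqref{bbm} from $t=+\infty$, since $\partial_x(1-\partial_x^2)^{-1}$ gains one derivative. For (gKdV), we take \eqref{out} as the definition. It is the class of solutions constructed by Martel \cite{Ma}, who also proved, for subcritical and critical powers, that $H^1$ convergence implies \eqref{out}.

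\smallskip

For $\beta=0$ and $f(u)=au^2+bu^3$ (the KdV, mKdV and Gardner equations), \eqref{eq} is integrable and collisions are elastic; see \cite{Miura}. The (BBM) equation was introduced in \cite{Pe,BBM} as an alternative to KdV for long water waves. Its collisions are so close to being elastic that careful computations \cite{ABM,BPS} were needed to detect a residue. Inelasticity has been proved in two perturbative regimes:
\begin{itemize}
\item[(a)] $c_2$ small, by Martel, Merle and Mizumachi \cite{MMM};
\item[(b)] $c_2$ close to $c_1$, by Martel and Merle \cite{MMbbm}.
\end{itemize}
The analogous results for the quartic (gKdV) equation are in \cite{MMcol,MMalmost}. For a general nonintegrable perturbation $f$ of $u^2$ or $u^3$, Mu\~noz \cite{Mu} proved inelasticity when $c_2\ll c_1\ll1$.

A nonperturbative result was obtained by Martel and Merle \cite{MM} for the quartic (gKdV) equation with $\frac34<c_2/c_1<1$, and for $N$ solitons with close speeds. They expressed the expectation that the absence of pure $2$-solitons holds for all speeds and for general nonintegrable models.

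\subsection{Statement of the results}
Our main result settles the question for (BBM).

\begin{theorem}\label{th:1}
Let $\beta=1$, $f(u)=u^2$, $0<c_2<c_1$ and $\Delta_1,\Delta_2\in\RR$. Let $u(t)$ be the $H^1$ solution of \eqref{eq} such that
$$\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^2Q_{c_j}(\cdot-c_jt-\Delta_j)\Big\|_{H^1}=0.$$
Then there exist no $N\ge1$, $0<c_N^-<\dots<c_1^-$ and $\Delta_j^-\in\RR$ such that
$$\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1}^NQ_{c_j^-}(\cdot-c_j^-t-\Delta_j^-)\Big\|_{H^1}=0.$$
For $\beta=1$ and $f(u)=u^3$, there is no pure $2$-soliton, whatever the speeds.
\end{theorem}

For (gKdV), the criterion involves the function
\begin{equation}\label{defW}
W(s)=f'(s)-\frac{6f(s)}s+\frac{12F(s)}{s^2}=\frac1{2s^2}\int_0^s(s-r)^2r^2f^{(4)}(r)\,dr .
\end{equation}
The second expression follows from $(s^2W)'''=s^2f^{(4)}$. Thus $W$ vanishes identically exactly in the integrable cases.

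\begin{theorem}\label{th:2}
Let $\beta=0$ and let $c_2<c_1$ be admissible. Assume that $W\le0$ and $W\not\equiv0$ on $(0,Q_{c_1}(0)]$. Then \eqref{eq} has no pure $2$-soliton with speeds $c_1,c_2$.
In particular, this holds if $f^{(4)}\le0$ and $f^{(4)}\not\equiv0$ on this interval.
\end{theorem}

For example, Theorem \ref{th:2} covers all admissible speeds for the cubic--quintic nonlinearity $u^3-u^5$ and for $u^2-u^4$. The next result removes the restriction $c_2\ll c_1$ from the nonexistence statement of \cite{Mu}.

\begin{theorem}\label{th:3}
Let $\beta=0$ and $f(u)=u^m+O(u^{m+1})$ with $m\in\{2,3\}$. Assume that $f^{(p)}(0)\ne0$ for some $p\ge4$. There exists $c_0>0$ such that \eqref{eq} has no pure $2$-soliton with speeds $0<c_2<c_1<c_0$.
\end{theorem}

From \cite{MM} we take the idea of detecting inelasticity in the tail of the solution on the right, through a linear ODE attached to the fast soliton. To describe the proof, we set
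$$
k_j=\sqrt{\frac{c_j}{1+\beta c_j}},\quad \delta=c_1-c_2,\quad\lambda=k_2\delta,\quad y=x-c_1t,\quad Q=Q_{c_1},\quad L=L_{c_1},
$$
so that $Q_{c_j}$ decays like $e^{-k_j|x|}$. The function $e^{-\nu t}A(y)$ solves the equation linearized at $Q(y)$ if and only if
$$\cL_\nu A:=(LA)'+\nu\cB A=0 .$$
In estimates of the form $g(y)=O(\phi(y))$, the same bound is always understood for each derivative of $g$. The letter $\gamma$ denotes small positive constants. The proof has three parts.

\medskip
\noindent(a) \emph{Control of the speeds at $-\infty$.} For (BBM), the conservation laws reduce the problem to pure $2$-solitons (Section \ref{s2}).

\begin{lemma}\label{le:rig}
Let $\beta=1$ and $f(u)=u^2$. An outgoing $2$-soliton which is also an ingoing $N$-soliton is a pure $2$-soliton.
\end{lemma}

\noindent(b) \emph{Elasticity forces transparency.} Near the fast soliton, the tail of the slow one is a multiple of $e^{-\lambda t}e^{-k_2y}$. When it crosses the fast soliton, it can be partly converted into a second decaying mode $e^{-\lambda t}e^{-k'y}$. We say that a solution $B$ of $\cL_\lambda B=0$ is \emph{transparent} if, for some constants $b_\pm$ with $b_-\ne0$,
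\begin{equation}\label{transp}
e^{k_2y}B(y)-b_\pm=O(e^{-k_1|y|})\quad\hbox{as }y\to\pm\infty .
\end{equation}

\begin{proposition}\label{pr:A}
For any $\beta\ge0$ and any $f$, if \eqref{eq} has a pure $2$-soliton with speeds $c_1,c_2$, then there exists a transparent solution.
\end{proposition}

This is proved in Sections \ref{s3}--\ref{s5}. When $k'\ge k_2$, which for (gKdV) means $c_2\le c_1/3$, the converted mode is hidden behind the tail of the slow soliton. This is one of the obstructions identified in \cite{MM}. We overcome it by expanding the solution to high order in $e^{-\lambda t}$ and continuing a Laplace transform analytically up to $k'$.

\medskip
\noindent(c) \emph{ODE analysis.} In Section \ref{s6} we prove the following.

\begin{proposition}\label{pr:B}
Under the assumptions of Theorem \ref{th:1}, \ref{th:2} or \ref{th:3}, there is no transparent solution.
\end{proposition}

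For (BBM) and (mBBM), we use the monodromy of the ODE around a complex pole of the soliton, in the spirit of Ziglin \cite{Zi}. The obstruction is a logarithmic term of the kind met in the Painlev\'e test, which (BBM) is known to fail \cite{MO}. For (gKdV), a classical Moutard transformation (see \cite{AN}) replaces the potential $f'(Q)$ by $W(Q)$. A transformed potential plays a comparable role for kinks in \cite{KMMV}.

The three theorems follow from Lemma \ref{le:rig} and Propositions \ref{pr:A} and \ref{pr:B}.

\medskip
\noindent{\bf Comment on the assumptions.} We do not treat solutions with three or more solitons at both ends, and the proof gives no estimate of the size of the residue. For (gKdV), large solitons with $W\ge0$ are not covered; this includes the quartic equation, for which $W(s)=\frac25s^3$. Proposition \ref{pr:A} applies in that case, but the positivity argument of Section \ref{s62} does not.

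\section{Rigidity of the speeds}\label{s2}
We prove Lemma \ref{le:rig}. Let $c_j^-$ be the speeds at $-\infty$. We write $M(c)$ and $E(c)$ for the mass and energy of $Q_c$, and $I(c)=\int Q_c$.

\medskip
\noindent\emph{Step 1.} We claim that the sums of $M$, $E$ and $I$ over the solitons are the same at $+\infty$ and at $-\infty$. For $M$ and $E$, this follows from conservation. For $I$, let $R_j$ be the solitons at one end and let $\ve=u-\sum R_j$. With $\phi_\eta(x)=\sech(\eta x)$, we have
$$
\Big|\frac d{dt}\int\ve\phi_\eta\Big|=\Big|\int\Big(\ve_{xx}+u^2-\sum R_j^2\Big)\cB^{-1}\phi_\eta'\Big|\lesssim\eta^{\frac12}e^{-\gamma|t|}
$$
on the corresponding half-line of times. Integrating from infinity gives $|\int\ve(0)\phi_\eta|\lesssim\eta^{1/2}$. Hence both sums are equal to $\lim_{\eta\to0}\int u(0)\phi_\eta$.

\medskip
\noindent\emph{Step 2.} From $Q_c(x)=\frac{3c}2\sech^2\big(\frac x2\sqrt{c/(1+c)}\big)$, we compute
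$$
I(c)=6\sqrt{c(1+c)},\qquad M(c)=\frac{6\,c^{3/2}(6c+5)}{5\sqrt{1+c}},\qquad E'(c)=-cM'(c),
$$
$$
M'(c)>0,\qquad r(c):=\frac{I'(c)}{M'(c)}=\frac{5(2c+1)(c+1)}{c(24c^2+40c+15)} .
$$
The zeros $-1$ and $-\frac12$ of $r$ separate its poles $\frac{-10\pm\sqrt{10}}{12}$ and $0$. So the three residues are positive, and $r$ is strictly convex on $(0,\infty)$.

Let $n(c)=\#\{j:c_j^->c\}-\#\{j\le2:c_j>c\}$. Since $I$, $M$ and $E$ vanish at $c=0$, Step 1 gives
\begin{equation}\label{mom}
\int_0^\infty n(c)g(c)M'(c)\,dc=0\quad\hbox{for all }g\in{\rm span}(1,c,r).
\end{equation}
As $c$ decreases from $+\infty$, the integer $n(c)$ starts from $0$, and its downward jumps add up to at most $2$. Three sign changes would require at least $3$. So $n$ changes sign at most twice. By strict convexity of $r$, there is $g\in{\rm span}(1,c,r)$ with finitely many zeros such that $ng\ge0$. Then \eqref{mom} gives $n=0$, which proves the lemma.

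\section{Construction of the approximate solution}\label{s3}
\subsection{The linearized operator}
The function $e^{-kx+\omega(k)t}$ solves the linear part of \eqref{eq}, where
$$\omega(k)=\frac{k^3}{1-\beta k^2}.$$
The quotient $\omega(k)/k$ is increasing on $(0,k_1]$ and equals $c_j$ at $k_j$. The function $\ell(k)=c_1k-\omega(k)$ is strictly concave on $[0,k_1]$ and vanishes at both ends. Let $\ell_*=\ell(k_*)$ be its maximum. Note that $\ell(k_2)=\lambda$.

We write $\cL_\nu A=\cL_\nu^0A-(f'(Q)A)'$, where $\cL_\nu^0$ has constant coefficients. Then
$$\cL_\nu^0e^{-ky}=(1-\beta k^2)(\nu-\ell(k))\,e^{-ky}.$$
For $\nu>0$, this cubic polynomial in $k$ has no root on the imaginary axis, and it has a root $-k^0<-k_1$. For $0<\nu\le\ell_*$, the other two roots $\kI\le\kII$ are the solutions of $\ell(k)=\nu$ in $(0,k_1)$. By continuity, for every $\nu>0$ these two roots have positive real parts. For $\nu=\lambda$, one of them is $k_2$, and we denote the other by $k'$. The case $k'=k_2$ is allowed.

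\begin{lemma}\label{le:inv}
Let $\nu>0$ and $0<a\le k_1$. Assume that $h=O(e^{ay})$ for $y\le0$ and $h=O(e^{-\gamma y})$ for $y\ge0$. Then $\cL_\nu A=h$ has a solution satisfying the same bounds, with a possibly smaller $\gamma$.
\end{lemma}

\begin{proof}
The operator $\cL_\nu:H^3\to L^2$ is a compact perturbation of the isomorphism $\cL_\nu^0$. We check that it is injective, as in \cite{PW,MM}. If $\cL_\nu A=0$, the scalar products with $Q$ and with $\cB^{-1}LA$ give $(A,\cB Q)=0$ and $(LA,A)=0$. By \eqref{coer}, $A$ is a multiple of $Q'$. Since $\cL_\nu Q'=\nu\cB Q'\neq0$, we get $A=0$.

So there is a solution $A$, which belongs to every $H^s$. It is the convolution of $h+(f'(Q)A)'$ with the Green function of $\cL_\nu^0$. The latter is bounded by $Ce^{k^0y}$ for $y<0$ and decays exponentially for $y>0$. The bounds follow since $a\le k_1<k^0$.
\end{proof}

\subsection{The approximate solution}\label{s32}
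Let $u$ be an outgoing $2$-soliton. After a translation in $(t,x)$, we may assume $\Delta_1=\Delta_2=0$. For $x>0$, the function $Q_{c_2}$ solves an autonomous equation $q'=-k_2q+O(q^2)$ whose right-hand side is smooth near $0$. Hence $Q_{c_2}(x)=\Theta(e^{-k_2x})$, where $\Theta\in C^\infty([0,\infty))$, $\Theta(0)=0$ and $\Theta'(0)>0$. With $\tau=e^{-\lambda t}$, the two solitons are
$$R_1=Q(y),\qquad R_2=\Theta(\tau e^{-k_2y}).$$
Let $n_0\ge1$ be the largest integer such that $n_0k_2<k_1$. We set
$$V=R_1+R_2+Z,\qquad Z=\sum_{n=1}^{n_0}\tau^nA_n(y),$$
and $\cN(q,r,z)=f(q+r+z)-f(q)-f(r)-f'(q)z$. Then
$$
\mathcal E:=\cB V_t+(V_{xx}+f(V))_x=-\sum_{n=1}^{n_0}\tau^n\cL_{n\lambda}A_n+\partial_y\,\cN(Q,R_2,Z).
$$
Let $h_n(y)$ be the coefficient of $\tau^n$ in the Taylor expansion of $\cN(Q,R_2,Z)$ at $\tau=0$, for fixed $y$. We have $h_0=0$. Since $\partial_z\cN(q,0,0)=0$, $h_n$ depends only on $A_1,\dots,A_{n-1}$. We define $A_n$ inductively by
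\begin{equation}\label{defA}
\cL_{n\lambda}A_n=h_n' .
\end{equation}

\begin{claim}\label{cl:V}
The functions $A_n$ are well defined, and
\begin{equation}\label{decA}
A_n=O(e^{(k_1-nk_2)y})\ \hbox{ for }y\le0,\qquad A_n=O(e^{-\gamma y})\ \hbox{ for }y\ge0.
\end{equation}
Moreover, for all $s$ and $t\ge0$, $\|\mathcal E(t)\|_{H^s}\lesssim(1+t)e^{-k_1\delta t}$.
\end{claim}

\begin{proof}
Set $\eta=\tau e^{-k_2y}=e^{-k_2(y+\delta t)}$. Assume \eqref{decA} for the profiles already constructed, and set the others to zero. For $y\le0$,
$$\cN(Q,R_2,Z)=\cN\Big(Q,\Theta(\eta),\sum_j\eta^j\tilde A_j\Big),\qquad\tilde A_j=e^{jk_2y}A_j=O(e^{k_1y}).$$
Since $\cN(0,r,0)=0$, this function of $(\eta,y)$ and all its derivatives are bounded by $Ce^{k_1y}$ for $0\le\eta\le1$. Therefore $h_n=O(e^{(k_1-nk_2)y})$ for $y\le0$. For $y\ge0$, all the factors decay exponentially. Lemma \ref{le:inv} now gives $A_n$ and \eqref{decA}.

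By \eqref{defA}, $\mathcal E$ is the $y$-derivative of $\cN-\sum_{n\le n_0}\tau^nh_n$. We estimate this remainder in three regions, using $n_0k_2<k_1\le(n_0+1)k_2$.
\begin{itemize}
\item For $y\ge0$, it is $O(\tau^{n_0+1}e^{-\gamma y})$, and $\tau^{n_0+1}\le e^{-k_1\delta t}$.
\item For $-\delta t\le y\le0$, it is $O(e^{k_1y}\eta^{n_0+1})=O(e^{-k_1\delta t})$.
\item For $y\le-\delta t$, we have $\eta\ge1$. The functions $Q$, $Z$ and $\tau^nh_n$, and therefore also $\cN$, are
\begin{equation}\label{left}
O(e^{k_1y}\eta^{n_0})=O\big(e^{-k_1\delta t}e^{(k_1-n_0k_2)(y+\delta t)}\big).
\end{equation}
\end{itemize}
The claim follows.
\end{proof}

\subsection{Comparison with the solution}
We use the following energy estimate in the style of \cite{Ma}. It is proved in Appendix \ref{apA}. Set $\cV=f'(R_1)+f'(R_2)$.

\begin{lemma}\label{le:en}
Let $\nu>0$, and let $\ve$, continuous in time with values in every $H^s$, solve $\cB\ve_t+(\ve_{xx}+\cV\ve)_x=G$ for $t\ge0$. If $\|\ve(t)\|_{H^1}\lesssim e^{-\gamma t}$ and $\|G(t)\|_{H^1}\lesssim e^{-\nu t}$, then $\|\ve(t)\|_{H^1}\lesssim e^{-\nu t}$.
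\end{lemma}

\begin{proposition}\label{pr:V}
For all $\sigma<k_1\delta$, $s\ge0$ and $t\ge0$,
\begin{gather}
\|u-V\|_{H^s}+\|\partial_t(u-V)\|_{H^s}\lesssim e^{-\sigma t},\label{uV}\\
\|u-R_2\|_{H^s(x<c_2t)}+\|\partial_t(u-R_2)\|_{H^s(x<c_2t)}\lesssim e^{-\sigma t}.\label{uR}
\end{gather}
\end{proposition}

\begin{proof}
The function $\ve=u-V$ solves the equation of Lemma \ref{le:en} with
$$G=-\mathcal E-\big(f(V+\ve)-f(V)-\cV\ve\big)_x .$$
Fix $\gamma>0$ such that $\ve$ and $f'(V)-\cV$ are bounded by $C_se^{-\gamma t}$ in every $H^s$. Suppose that $\ve$ decays at a rate $\nu$ in every $H^s$. Then $G$ decays at the rate $\min(\sigma,\nu+\gamma)$, and so does $\ve$ in $H^1$, by Lemma \ref{le:en}. By interpolation, $\ve$ decays in every $H^s$ at any smaller rate. After finitely many steps, we reach any rate below $k_1\delta$. The equation then gives the bound on $\ve_t$. Finally, \eqref{uR} follows from \eqref{uV} and \eqref{left}.
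\end{proof}

\section{Decay on the right for ingoing two-solitons}\label{s4}
We need a standard weighted estimate (compare \cite{Kato,PW}), also proved in Appendix \ref{apA}.

\begin{lemma}\label{le:w}
Let $0\le a\le k_1$, and let $q$ be smooth with bounded derivatives. Let $P$ be an $H^3$ solution of $\cB P_t+P_{xxx}+(qP)_x=G$. Then, for $t\ge t_0$,
$$
\|e^{ax}P(t)\|_{L^2}\le e^{\mu(t-t_0)}\|e^{ax}P(t_0)\|_{L^2}+C\int_{t_0}^te^{\mu(t-t')}\|e^{ax}G(t')\|_{L^2}\,dt',
$$
where $\mu=\omega(a)+C\sup_{t'}\|q(t')\|_{W^{1,\infty}}$, and $C$ depends only on $\beta$ and $k_1$.
\end{lemma}

From now on, $\chi$ is a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\begin{lemma}\label{le:past}
Let $u$ be an ingoing $2$-soliton, and let $R_2^-=Q_{c_2}(x-c_2t-\Delta)$ be its slow soliton at $-\infty$. Then $z=u-R_2^-$ satisfies
\begin{equation}\label{past}
\forall t\in\RR,\ \forall a\in(0,k_1),\quad e^{ax}z(t)\in L^2 .
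\end{equation}
\end{lemma}

\begin{proof}
Fix $a\in(0,k_1)$. Since $\omega(a)-c_2a<a\delta<k_1\delta$, we can choose $\sigma>0$ with $\omega(a)-c_2a<\sigma<k_1\delta$. By \eqref{uR} applied to a translate of $u(-t,-x)$, both $z$ and $z_t$ are bounded by $C_se^{\sigma t}$ in $H^s(x>c_2t+\Delta)$ for $t\le0$. Moreover,
\begin{equation}\label{eqz}
\cB z_t+z_{xxx}+(q_0z)_x=0,\qquad q_0=\int_0^1f'(R_2^-+\theta z)\,d\theta .
\end{equation}
For $K$ large, set $P=\chi(x-c_2t-K)z$ and $q=\chi(x-c_2t-K+1)q_0$. Then $P$ solves the equation of Lemma \ref{le:w}. The source $G$ consists of commutators supported in $K\le x-c_2t\le K+1$, so that
$$\|G(t)\|_{L^2}\lesssim e^{\sigma t},\qquad\|e^{ax}G(t)\|_{L^2}\lesssim e^{(\sigma+c_2a)t}.$$
For $t\le-T$, the norm $\|q(t)\|_{W^{1,\infty}}$ is as small as we wish if $K$ and $T$ are large.

Write the Duhamel formula for $P$ on $[t_0,-T]$, using the propagator of the equation with potential $q$, and let $t_0\to-\infty$. By Lemma \ref{le:w} with the exponent $0$, the contribution of $P(t_0)$ tends to $0$ in $L^2$. By the same lemma with the exponent $a$, the integral term converges in $e^{-ax}L^2$, because $\omega(a)<\sigma+c_2a$. Thus $e^{ax}z(-T)\in L^2$ for all large $T$. Lemma \ref{le:w} applied to \eqref{eqz} propagates this property to all later times.
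\end{proof}

\section{Asymptotics on the right. Proof of Proposition \ref{pr:A}}\label{s5}
Let $u$ be a pure $2$-soliton, normalized at $+\infty$ as in Section \ref{s32}, and let $z=u-R_2^-$ as in Lemma \ref{le:past}. We compare the expansion of $z$ as $t\to+\infty$ with the decay \eqref{past}. Throughout this section, $t\ge0$, and norms are taken on $\{y>0\}$.

\medskip
\noindent\emph{Step 1. Expansion of $z$.} Let $\bar\ell=\max_{[0,k']}\ell$. If $k'<k_2$, then $k'<k_*$ and $\bar\ell=\lambda$. If $k'\ge k_2$, then $k_2\le k_*\le k'$ and $\bar\ell=\ell(k_*)\le k_*\delta$. In both cases,
$$\lambda\le\bar\ell<k_1\delta .$$
Let $n_1$ be the largest integer such that $n_1\lambda\le\bar\ell$. Then $1\le n_1\le n_0$. Fix $\sigma$ such that
$$\bar\ell<\sigma<\min\big(k_1\delta,(n_1+1)\lambda\big).$$
Since $R_2^-=\Theta(e^{k_2\Delta}\tau e^{-k_2y})$, Proposition \ref{pr:V} and Taylor's formula give
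\begin{equation}\label{rho}
z=\sum_{n=0}^{n_1}\tau^nC_n(y)+\rho,\qquad\|\rho\|_{H^s}+\|\rho_t\|_{H^s}\lesssim e^{-\sigma t},
\end{equation}
where
$$C_0=Q,\qquad C_n=A_n+\frac{\Theta^{(n)}(0)}{n!}(1-e^{nk_2\Delta})e^{-nk_2y}\quad(n\ge1).$$
Set $g(\tau,y)=f(R_2^-+\sum\tau^nC_n)-f(R_2^-)$, and let $g_n(y)$ be its Taylor coefficients at $\tau=0$. We insert \eqref{rho} in \eqref{eqz}. Since $\sigma>n_1\lambda$, we may identify the coefficients of $\tau^n$, and we find
\begin{gather}
\cL_{n\lambda}^0C_n=g_n'\qquad(0\le n\le n_1),\label{eqC}\\
\cB\rho_t+\rho_{xxx}+(q_1\rho)_x=-\partial_y\Big(g-\sum_{n=0}^{n_1}\tau^ng_n\Big),\qquad q_1=\int_0^1f'(u-\theta\rho)\,d\theta .\label{eqrho}
\end{gather}

Let $\kappa>0$ be the supremum of the numbers $a$ such that $C_n=O(e^{-ay})$ for all $0\le n\le n_1$. The key point is the following.

\begin{claim}\label{cl:k}
$\kappa>k'$.
\end{claim}

In Steps 2--4, we assume for contradiction that $\kappa\le k'$. In particular, $\kappa<k_1$ and $\ell<\sigma$ on $[0,\kappa]$.

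\medskip
\noindent\emph{Step 2. The slowest mode.} Since $f'(0)=0$, the function $g$ is at least quadratic in exponentially decaying functions, and it vanishes when all the $C_n$ do. Hence, for some $\gamma>0$, $g$ and its derivatives in $(\tau,y)$ are bounded by $Ce^{-(\kappa+2\gamma)y}$.

For $1\le n\le n_1$, we have $n\lambda\le\ell_*$, so the characteristic roots of $\cL^0_{n\lambda}$ are real. Thus \eqref{eqC} gives, for a smaller $\gamma$,
\begin{equation}\label{pi}
C_n=\pi_n(y)e^{-\kappa y}+O(e^{-(\kappa+\gamma)y}).
\end{equation}
Here $\pi_n$ is a polynomial of degree at most $1$, which is zero unless $\ell(\kappa)=n\lambda$. This also holds for $n=0$, with $\pi_0=0$. By the definition of $\kappa$, exactly one of the $\pi_n$ is nonzero.

\medskip
\noindent\emph{Step 3. Weighted decay of $\rho$.} We claim that
\begin{equation}\label{wrho}
\|e^{ay}\rho(t)\|_{L^2}\lesssim e^{-\nu t}\quad\hbox{for all }0<a<\kappa\hbox{ and }\nu<\ell(a).
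\end{equation}
For $K\ge1$, set $P=\chi(y-K)\rho$ and $q=\chi(y-K+1)q_1$. By \eqref{rho}, \eqref{eqrho} and Step~2,
\begin{equation}\label{eqP}
\cB P_t+P_{xxx}+(qP)_x=G,\qquad\|e^{(\kappa+\gamma)y}G(t)\|_{L^2}\lesssim e^{-\sigma t},
\end{equation}
and $G$ is supported in $\{y\ge K\}$. By \eqref{past} and \eqref{pi}, $e^{ay}P(t)\in L^2$ for all $t$. If $K$ and $T$ are large, $\|q(t)\|_{W^{1,\infty}}$ is as small as we wish for $t\ge T$. Since $e^{ay}=e^{-c_1at}e^{ax}$ and $\ell(a)<\sigma$, Lemma \ref{le:w} gives \eqref{wrho} for $P$. The region $y<K+1$ is controlled by \eqref{rho}.

We now fix $K=1$. From \eqref{wrho} and $\rho(y)^2\le2\|\rho\|_{L^2(y,\infty)}\|\rho_y\|_{L^2}$, we obtain $|q|\lesssim e^{-\gamma y}$ uniformly in $t$, for a smaller $\gamma$.

\medskip
\noindent\emph{Step 4. Analytic continuation.} For $0<k<\kappa$, let $J(t,k)=\int e^{ky}P(t)\,dy$. By \eqref{eqP},
$$
(1-\beta k^2)\big(\partial_t+\ell(k)\big)J=\Gamma(t,k):=\int e^{ky}\,(G+kqP)\,dy .
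$$
For small $k>0$, estimate \eqref{wrho} with $a=\kappa/2$ shows that $e^{\ell(k)t}J(t,k)\to0$ as $t\to+\infty$. Therefore, for such $k$,
\begin{equation}\label{lap}
(1-\beta k^2)J(0,k)=-\int_0^\infty e^{\ell(k)t}\,\Gamma(t,k)\,dt .
\end{equation}

We check that the right-hand side is holomorphic in a complex neighborhood of each $\bar k\in(0,\kappa]$. For the term involving $G$, this follows from \eqref{eqP} and $\ell(\bar k)<\sigma$. For the other term, choose $\theta\in(0,1)$ such that $\theta\bar k>\bar k-\gamma$. Then choose $a<\bar k$ close to $\bar k$, and $\nu<\ell(a)$ close to $\ell(a)$, so that
$$\theta a>\bar k-\gamma,\qquad\theta\nu+(1-\theta)\sigma>\ell(\bar k).$$
For complex $k$ close to $\bar k$, H\"older's inequality, \eqref{rho} and \eqref{wrho} give
$$
\int|e^{ky}qP|\,dy\lesssim\|e^{\theta ay}\rho\|_{L^2}\le\|e^{ay}\rho\|_{L^2}^\theta\|\rho\|_{L^2}^{1-\theta}\lesssim e^{-(\theta\nu+(1-\theta)\sigma)t}.
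$$
So the integral in \eqref{lap} converges uniformly near $\bar k$.

The left-hand side of \eqref{lap} is analytic on $(0,\kappa)$. Hence \eqref{lap} holds on this whole interval, and $J(0,k)$ stays bounded as $k\uparrow\kappa$. On the other hand,
$$J(0,k)=\int e^{ky}\chi(y-1)\Big(z(0)-\sum_{n=0}^{n_1}C_n\Big)dy .$$
The contribution of $z(0)$ stays bounded by \eqref{past}, since $\kappa<k_1$. The contribution of the sum is unbounded by Step 2. This contradiction proves Claim \ref{cl:k}.

\medskip
\noindent\emph{Step 5. Conclusion.} Let $B=A_1+\Theta'(0)e^{-k_2y}$. Since $h_1=\Theta'(0)f'(Q)e^{-k_2y}$ and $\cL_\lambda^0e^{-k_2y}=0$, equation \eqref{defA} gives $\cL_\lambda B=0$. By \eqref{decA}, $B$ satisfies \eqref{transp} at $-\infty$, with $b_-=\Theta'(0)>0$. By Claim \ref{cl:k}, for some $a>k'$,
\begin{equation}\label{Bplus}
B=\Theta'(0)e^{k_2\Delta}e^{-k_2y}+O(e^{-ay})\quad\hbox{as }y\to+\infty .
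\end{equation}
In particular $B=O(e^{-\min(a,k_2)y})$. We now use the equation $\cL_\lambda^0B=(f'(Q)B)'$, where $f'(Q)=O(e^{-k_1y})$ and $k_2,k'<k_1$. Up to an error $O(e^{-(k_1+\min(a,k_2))y})$, the function $B$ is a linear combination of $e^{-k_2y}$ and $e^{-k'y}$, the latter being replaced by $ye^{-k_2y}$ if $k'=k_2$. By \eqref{Bplus}, the second coefficient is zero. Thus $B=O(e^{-k_2y})$, and using the equation once more, we obtain \eqref{transp} at $+\infty$. Proposition \ref{pr:A} is proved.

\section{ODE analysis. Proof of Proposition \ref{pr:B}}\label{s6}
We argue by contradiction and let $B$ be a transparent solution.

\subsection{The BBM and mBBM equations}
Let $\beta=1$ and $f(u)=u^p$ with $p\in\{2,3\}$. We take $k_1y$ as the new variable, still denoted by $y$. The equation $\cL_\lambda B=0$ becomes
\begin{equation}\label{ode}
B'''+\mu B''+((U-1)B)'-\Lambda B=0,\qquad U(y)=\frac{p(p+1)}2\sech^2\Big(\frac{p-1}2y\Big),
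\end{equation}
where $\Lambda=\lambda/(c_1k_1)>0$ and $\mu=k_1^2\Lambda>0$. We keep the names $\kI$, $\kII$, $k^0$ for the rescaled exponents, so that
\begin{equation}\label{fact}
X^3-\mu X^2-X+\Lambda=(X-\kI)(X-\kII)(X+k^0),\qquad0<\kI\le\kII<1<k^0 .
\end{equation}
With $k=k_2/k_1\in\{\kI,\kII\}$, we have $e^{ky}B-b_\pm=O(e^{-|y|})$ as $y\to\pm\infty$.

The function $U$ is meromorphic, with period $2y_0$ and poles $y_0+2y_0\mathbb Z$, where $y_0=i\pi/(p-1)$.

\begin{claim}\label{cl:pole}
{\rm(i)} If a solution of \eqref{ode} is continued once around $y_0$, the difference of the two determinations tends to $0$ as $y\to y_0$ along any ray.

{\rm(ii)} A solution which is single-valued near $y_0$ is holomorphic at $y_0$ and vanishes there.
\end{claim}

\begin{proof}
With $\xi=y-y_0$, we have
$$U=-12\xi^{-2}+1+O(\xi^2)\quad(p=2),\qquad U=-6\xi^{-2}+2+O(\xi^2)\quad(p=3).$$
So $y_0$ is a regular singular point. The indicial polynomial is
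$$
\mathcal I(s)=(s+3)(s-2)(s-4)\quad(p=2),\qquad\mathcal I(s)=(s+2)(s-2)(s-3)\quad(p=3).
$$
Let $s_0$ be its negative root. By Frobenius theory, every solution has the form $\alpha\xi^{s_0}+o(|\xi|^{s_0})$ in sectors of any finite opening, and it tends to $0$ if $\alpha=0$. Since $s_0$ is an integer, $\alpha$ is the same for all determinations. This proves (i).

A single-valued solution $A$ is meromorphic at $y_0$. By \eqref{ode}, $\Lambda A$ is the derivative of a meromorphic function, so its residue is zero. Suppose that $\alpha\neq0$, say $\alpha=1$.

For $p=3$, write $A=\xi^{-2}+a_1\xi^{-1}+\cdots$. The coefficient of $\xi^{-4}$ in \eqref{ode} gives $12a_1+6\mu=0$. The residue is $a_1=-\mu/2\ne0$.

For $p=2$, write $A=\xi^{-3}+a_1\xi^{-2}+a_2\xi^{-1}+\cdots$. The coefficients of $\xi^{-5}$ and $\xi^{-4}$ give $24a_1+12\mu=0$ and $30a_2+6\mu a_1=0$. The residue is $a_2=\mu^2/10\ne0$.

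In both cases we reach a contradiction. So $\alpha=0$, and (ii) follows.
\end{proof}

In the variables $e^{\mp(p-1)y}$, the ends $\re y\to\pm\infty$ are also regular singular points. In each half-plane $\pm\re y>0$, solutions are therefore finite sums of terms $y^je^{-ry}$, with $r$ real, multiplied by convergent power series in $e^{\mp(p-1)y}$. In particular, exponential bounds which hold on the real axis hold in every horizontal strip.

By \eqref{fact}, the solutions tending to $0$ at $-\infty$ are the multiples of a single solution
$$A_0(y)=\sum_{n\ge0}\tilde a_ne^{s_ny},\qquad s_n=k^0+n(p-1),\quad\tilde a_0=1,\quad\re y<0 .$$

\begin{claim}\label{cl:pos}
$A_0(y_0-s)$ does not tend to $0$ as $s\downarrow0$.
\end{claim}

\begin{proof}
For $s>0$, we have $e^{-k^0y_0}A_0(y_0-s)=\sum a_ne^{-s_ns}$ with $a_n=(-1)^n\tilde a_n$, and
$$U(y_0-s)=-2p(p+1)\sum_{j\ge1}je^{-j(p-1)s}.$$
By \eqref{ode} and \eqref{fact}, for $n\ge1$,
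$$(s_n-k^0)(s_n+\kI)(s_n+\kII)\,a_n=2p(p+1)\,s_n\sum_{j=1}^nj\,a_{n-j}.$$
Hence all the $a_n$ are positive, and $|A_0(y_0-s)|\ge e^{-k^0s}$.
\end{proof}

We can now conclude. Let $B_\pm$ be the holomorphic extension of $B$ to the half-plane $\pm\re y>0$. The map
$$(\mathcal SA)(y)=e^{-2ky_0}A(y-2y_0)$$
sends solutions to solutions and fixes the function $e^{-ky}$. By transparency, the solution $\mathcal SB_+-B_+$ is $O(e^{-(k+1)y})$ at $+\infty$. It is therefore zero, since $k+1>\kII$. Similarly, $\mathcal SB_--B_-$ is $O(e^{(1-k)y})$ at $-\infty$, so that
$$\mathcal SB_--B_-=bA_0\quad\hbox{for some }b\in\mathbb C .$$
The function $B_-$ is the continuation of $B_+$ across the segment $(-y_0,y_0)$. Hence $\mathcal SB_-$ is the continuation of $\mathcal SB_+=B_+$ across the segment $(y_0,3y_0)$. Thus $bA_0$ is the difference of two determinations of $B$ around $y_0$. Claims \ref{cl:pole}\,(i) and \ref{cl:pos} force $b=0$.

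It follows that $e^{ky}B$ is single-valued and $2y_0$-periodic. By Claim \ref{cl:pole}\,(ii), it is entire and vanishes at $y_0$. It is also bounded, by transparency. So it is identically zero, which contradicts $b_-\ne0$.

\subsection{The gKdV equation}\label{s62}
Let $\beta=0$, so that $c_1=k_1^2$.

\medskip
\noindent\emph{Step 1. Moutard transformation.} Set $U_0=f'(Q)-c_1$ and $w=\lambda^{-1}(B''+U_0B)$. Then $w'=B$ and
$$w'''+U_0w'=\lambda w .$$
Let $\theta=Q'/Q$. The equation $Q'''+U_0Q'=0$ reads $\theta''+3\theta\theta'+\theta^3+U_0\theta=0$. Define $\zeta$ by
\begin{equation}\label{defz}
\lambda\zeta=\lambda w-2\theta w''+2(\theta'+\theta^2)w' .
\end{equation}
Multiplying by $Q$ and differentiating, we find $(Q\zeta)'=Qw'-Q'w$. Therefore
\begin{align*}
\zeta'&=w'-\theta(w+\zeta),\\
\zeta''&=w''-2\theta w'+(\theta^2-\theta')(w+\zeta),\\
\zeta'''&=w'''-2\theta w''+(2\theta^2-4\theta')w'+(U_0+6\theta')\theta(w+\zeta).
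\end{align*}
Together with \eqref{defz}, this gives $\zeta'''+(U_0+6\theta')\zeta'=\lambda\zeta$. From $Q''=c_1Q-f(Q)$ and $(Q')^2=c_1Q^2-2F(Q)$, we obtain $\theta'=2F(Q)/Q^2-f(Q)/Q$. Hence
$$U_0+6\theta'=W(Q)-c_1 .$$
Since $\theta\pm k_1=O(e^{-k_1|y|})$ as $y\to\pm\infty$, the function $\zeta$ also satisfies \eqref{transp}, with constants $\lambda^{-1}(k_1\mp k_2)^2b_\pm$.

As before, we take $k_1y$ as the new variable and rescale the exponents. We arrive at
\begin{equation}\label{odez}
\zeta'''+(\mathcal W-1)\zeta'=\Lambda\zeta,\qquad\mathcal W(y)=c_1^{-1}W\big(Q(y/k_1)\big).
\end{equation}
The potential $\mathcal W$ is even, and $\mathcal W=O(e^{-3|y|})$ by \eqref{defW}. Moreover, \eqref{fact} holds with $\mu=0$, so that $\Lambda=\kI\kII(\kI+\kII)$.

\medskip
\noindent\emph{Step 2. An orthogonality relation.} Let $\Phi=e^{\kII s}*e^{\kI s}*e^{-k^0s}$, where $*$ is the convolution on $s\ge0$. Then
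\begin{equation}\label{Phi}
\Phi'=e^{\kII s}*\frac{\kI e^{\kI s}+k^0e^{-k^0s}}{\kI+k^0},\qquad0\le\Phi'(s)\le se^{\kII s}.
\end{equation}
For ${\rm J}\in\{{\rm I},{\rm II}\}$, the Volterra equation
\begin{equation}\label{volt}
\zeta_{\rm J}(y)=e^{-k^{\rm J}y}+\int_y^\infty\Phi(y'-y)\,\mathcal W(y')\,\zeta_{\rm J}'(y')\,dy'
\end{equation}
defines a solution of \eqref{odez} such that $\zeta_{\rm J}=e^{-k^{\rm J}y}(1+O(e^{-y}))$ at $+\infty$. It also gives $\zeta_{\rm II}=O(|y|e^{-\kII y})$ at $-\infty$. If $\kI=\kII$, the two solutions coincide. No nonzero solution is $O(e^{-y})$ at $+\infty$. Hence $\zeta$ is a nonzero multiple of the solution $\zeta_{\rm J}$ for which $k^{\rm J}=k_2/k_1$. Let $\zeta_{\rm K}$ be the other one.

\begin{claim}\label{cl:orth}
$\displaystyle\int_\RR\mathcal W(y)\,\zeta_{\rm II}'(y)\,e^{\kI y}\,dy=0$.
\end{claim}

\begin{proof}
Set $\Omega(\phi,\psi)=\psi'\phi''-\phi'\psi''-\Lambda\phi\psi$. If $\phi$ solves \eqref{odez}, then
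\begin{equation}\label{dOm}
\Omega(\phi,\psi)'=-\phi'\big(\psi'''+(\mathcal W-1)\psi'+\Lambda\psi\big).
\end{equation}
Write $\check\psi(y)=\psi(-y)$. By \eqref{dOm}, $\Omega(\zeta_{\rm I},\check\zeta_{\rm II})$ and $\Omega(\zeta_{\rm II},\check\zeta_{\rm I})$ are constant. Evaluating them at $y=0$, we see that they have the same value $\Omega_0$.

The relation $\Lambda=\kI\kII(\kI+\kII)$ gives
$$\Omega(e^{-\kI y},e^{\kII y})=\Omega(e^{-\kII y},e^{\kI y})=0 .$$
By transparency, $\check\zeta_{\rm J}=e^{k^{\rm J}y}({\rm const}+O(e^{-y}))$ at $+\infty$. Since $\kII-\kI<1$, it follows that
$$\Omega_0=\lim_{y\to+\infty}\Omega(\zeta_{\rm K},\check\zeta_{\rm J})=0 .$$

Next, $\check\zeta_{\rm I}=e^{\kI y}(1+O(e^{y}))$ at $-\infty$. So $\Omega(\zeta_{\rm II},e^{\kI y})$ tends to $\Omega_0=0$ at $-\infty$. It also tends to $0$ at $+\infty$. By \eqref{dOm}, its derivative is $-\kI\mathcal W\zeta_{\rm II}'e^{\kI y}$. The claim follows by integration.
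\end{proof}

\noindent\emph{Step 3. Conclusion.} Set $h=-e^{\kII y}\zeta_{\rm II}'/\kII$. Differentiating \eqref{volt} and using \eqref{Phi}, we obtain
\begin{equation}\label{eqh}
h(y)=1-\int_y^\infty H(y'-y)\,\mathcal W(y')\,h(y')\,dy',\qquad0\le H(s)\le s,
\end{equation}
where $H(s)=e^{-\kII s}\Phi'(s)$. Claim \ref{cl:orth} reads
\begin{equation}\label{final}
\int_\RR\mathcal W(y)\,h(y)\,e^{-(\kII-\kI)y}\,dy=0 .
\end{equation}

Under the assumptions of Theorem \ref{th:2}, we have $\mathcal W\le0$ and $\mathcal W\not\equiv0$. All the terms of the Neumann series for \eqref{eqh} are nonnegative, so $h\ge1$. This contradicts \eqref{final}.

Under the assumptions of Theorem \ref{th:3}, let $p\ge4$ be the smallest integer such that $f^{(p)}(0)\ne0$. By \eqref{defW}, $W(s)=\alpha s^{p-1}(1+O(s))$ with $\alpha\ne0$. Small speeds are admissible. As $c_1\to0$, the function $c_1^{-1/(m-1)}Q(y/k_1)$ is uniformly bounded by $Ce^{-|y|}$ and converges to the soliton $Q_*$ of speed $1$ associated with $u^m$. Hence
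$$\mathcal W=\epsilon\,\mathcal W_0,\qquad\epsilon=\alpha c_1^{\frac{p-m}{m-1}}\to0,\qquad0\le\mathcal W_0\le Ce^{-3|y|},\qquad\mathcal W_0\to Q_*^{p-1}.$$
By \eqref{eqh}, $|h(y)-1|\le C|\epsilon|(1+|y|)$, where $C$ does not depend on $c_2$. Since $\mathcal W_0$ is even and $0\le\kII-\kI<1$,
$$\int\mathcal W_0\,h\,e^{-(\kII-\kI)y}\ge\int\mathcal W_0-C|\epsilon|>0$$
for $c_1$ small. This again contradicts \eqref{final}, and Proposition \ref{pr:B} is proved.

\appendix
\section{Proof of Lemmas \ref{le:en} and \ref{le:w}}\label{apA}
\subsection{Proof of Lemma \ref{le:en}}
We write $\|\cdot\|=\|\cdot\|_{H^1}$. We may assume that $\gamma\le\nu$ and that $t$ is large. Let $c(t,x)=\phi(x/t)$, where $\phi$ is smooth and monotone, takes its values in $[c_2,c_1]$, and is equal to $c_j$ near $c_j$. Define
$$
\mathcal F=\int\ve_x^2-\cV\ve^2+c\,(\ve^2+\beta\ve_x^2),\qquad b_j=(\ve,\cB R_j),\qquad d_j=(\ve,\cB\partial_xR_j).
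$$
A direct computation gives
\begin{align*}
\mathcal F'={}&-\int(\cV_t+c\cV_x)\ve^2+\int c_t(\ve^2+\beta\ve_x^2)+\int\big(-3c_x\ve_x^2+(c_{xxx}+c_x\cV)\ve^2\big)\\
&+2\beta\int(c_x\ve)_x\,\ve_t+2(-\ve_{xx}-\cV\ve,\cB^{-1}G)+2(c\ve,G).
\end{align*}
The function $\cV_t+c\cV_x$ is exponentially small, and the derivatives of $c$ are bounded by $C/t$. For $\beta>0$, the equation gives $\|\ve_t\|_{L^2}\lesssim\|\ve\|+\|G\|$. Thus
\begin{equation}\label{dF}
|\mathcal F'|\lesssim t^{-1}\|\ve\|^2+\|\ve\|\,\|G\| .
\end{equation}

Decompose $\ve=\tilde\ve+\sum a_j\partial_xR_j$ with $(\tilde\ve,\cB\partial_xR_j)=0$. Then $\|\ve\|\lesssim\|\tilde\ve\|+\sum|d_j|$. Let $L_j=-\partial_x^2+c_j\cB-f'(R_j)$. Up to errors bounded by $C(e^{-\gamma t}\|\ve\|+\|G\|)$, we have $b_j'=-(\ve,L_j\partial_xR_j)$ and $d_j'=-(\ve,L_j\partial_x^2R_j)$. Since $L_j\partial_xR_j=0$, this gives
\begin{equation}\label{db}
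|b_j'|\lesssim e^{-\gamma t}\|\ve\|+\|G\|,\qquad|d_j'|\lesssim\|\tilde\ve\|+e^{-\gamma t}\|\ve\|+\|G\| .
\end{equation}
By \eqref{coer} and a partition of unity adapted to the two solitons,
\begin{equation}\label{cF}
\|\tilde\ve\|^2\lesssim|\mathcal F|+b_1^2+b_2^2+e^{-\gamma t}\|\ve\|^2 .
\end{equation}

Set
$$
m(t)=\sup_{t'\ge t}e^{\gamma(t'-t)}\|\ve(t')\|,\qquad r(t)=t^{-\frac12}m(t)+m(t)^{\frac12}e^{-\frac\nu2t}+e^{-\nu t}.
$$
Both $e^{\gamma t}m(t)$ and $e^{\gamma t}r(t)$ are finite and nonincreasing. Integrating \eqref{dF} and the first estimate of \eqref{db} on $[t,\infty)$, and using \eqref{cF}, we obtain $\|\tilde\ve(t)\|\lesssim r(t)$. The second estimate of \eqref{db} then gives $|d_j(t)|\lesssim r(t)$. Hence $\|\ve(t)\|\lesssim r(t)$, and so $m(t)\lesssim r(t)$. For large $t$, this implies $m(t)\lesssim e^{-\nu t}$.

\subsection{Proof of Lemma \ref{le:w}}
Let $v=e^{ax}P$ and $D=\partial_x-a$. Since $\beta a^2<1$, the operator $1-\beta D^2$ is invertible on $L^2$, and
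$$v_t=\omega(-D)v-(1-\beta D^2)^{-1}\big(D(qv)-e^{ax}G\big).$$
We have $\re\omega(a+i\xi)\le\omega(a)$ for all $\xi\in\RR$. For $\beta=0$, this is because $\re(a+i\xi)^3=a^3-3a\xi^2$. For $\beta>0$ and $k=a+i\xi$, it follows from
$$
\beta\omega(k)=\frac k{1-\beta k^2}-k,\qquad\re\frac k{1-\beta k^2}=\frac{a(1-\beta a^2-\beta\xi^2)}{|1-\beta k^2|^2}\le\frac a{1-\beta a^2}.
$$
For $\beta>0$, the operator $(1-\beta D^2)^{-1}D$ is bounded on $L^2$. For $\beta=0$, we use $(D(qv),v)=\int(\frac12q_x-aq)v^2$. The estimate follows by taking the scalar product of the equation with $v$.

It remains to justify that $v$ stays in $L^2$. For $\beta>0$, the equation for $P$ is a bounded perturbation of a transport equation, both on $L^2$ and on $L^2\cap e^{-ax}L^2$, and we use uniqueness in $L^2$. For $\beta=0$, we first apply the energy estimate with the bounded weights $e^{2ax}/(1+\eta e^{2ax})$ and then let $\eta\to0$, as in \cite{Kato}.

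\end{document}
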